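\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\vv}{\mathbf v}
\newcommand{\vH}{\mathbf H}
\newcommand{\hH}{\hat{\mathbf H}}
\newcommand{\e}{\mathbf e}
\newcommand{\n}{\mathbf n}
\newcommand{\uu}{\mathbf u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
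\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Global motion of plasma-vacuum interfaces]{On the global motion of plasma-vacuum interfaces of large amplitude in ideal incompressible MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Global classical solutions are constructed for the three-dimensional plasma-vacuum interface problem of ideal incompressible magnetohydrodynamics (MHD), when the plasma is horizontally periodic and infinitely deep and the magnetic field crosses the interface. There is no viscosity, resistivity or surface tension, no Taylor sign condition is imposed, and the vacuum field obeys the pre-Maxwell equations. The interface need not be close to a plane. Without gravity, every smooth periodic surface transversal to a uniform field is a nonlinearly stable equilibrium. With gravity, the flat interface is asymptotically stable in every uniform non-horizontal field, and an arbitrary smooth graph in a strong vertical field evolves for all time and flattens according to an explicit law. The proof rests on a monotonicity identity and on a first order parabolic system on the interface, which describes the emission of Alfv\'en waves.
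\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the long time behavior of the free interface between a vacuum and an inviscid, incompressible, perfectly conducting plasma. Let $\T=\R/2\pi\mathbb Z$. The cylinder $\T^2\times\R$ is divided by a moving surface $\Gamma_t$ into the plasma region $\Omega_t^+$ below and the vacuum region $\Omega_t^-$ above. The unit normal $\n$ points into the vacuum. The velocity $\vv$, the pressure $p$ and the magnetic field $\vH$ of the plasma, and the vacuum field $\hH$, satisfy
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\vv_t+\vv\cdot\nb\vv+\nb\big(p+\tfrac12|\vH|^2+gx_3\big)=\vH\cdot\nb\vH&&\text{in }\Omega_t^+,\\
&\vH_t+\vv\cdot\nb\vH=\vH\cdot\nb\vv,\quad\dv\vv=\dv\vH=0&&\text{in }\Omega_t^+,\\
&\curl\hH=0,\quad\dv\hH=0&&\text{in }\Omega_t^-,
\end{aligned}\right.
\end{equation}
where $g\ge0$ is the gravity. At infinity the plasma is at rest, and both fields tend to a constant non-horizontal vector. By rescaling time and changing the sign of the fields, we take it to be $\e=(e_1,e_2,1)$. The interface is a graph in this direction:
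\[
\Gamma_t=\Gamma[h(t)],\qquad\Gamma[h]=\{(y',0)+h(y')\e:\ y'\in\T^2\}.
\]

The magnetic flux and the stress are continuous across $\Gamma_t$:
\[
\llbracket\vH\cdot\n\rrbracket=0,\qquad\llbracket(p+\tfrac12|\vH|^2)\n-(\vH\cdot\n)\vH\rrbracket=0,
\]
with $p=0$ in the vacuum. These conditions allow two regimes. In the \emph{tangential} regime $\vH\cdot\n=0$, and only the total pressure is continuous. We study the \emph{transversal} regime $\vH\cdot\n\ne0$, in which the boundary conditions are
\begin{equation}\label{bc}
p=0,\quad\vH=\hH\quad\text{on }\Gamma_t,\qquad\Gamma_t\text{ moves with normal velocity }\vv\cdot\n.
\end{equation}
The vacuum electric field has been eliminated, as in \cite{WX}.

The mathematical theory of the ideal problem has been developed in the tangential regime. Under the Taylor sign condition, a priori estimates are due to Hao and Luo \cite{HL} and Hao \cite{Hao}. Local well-posedness with zero vacuum field was proved by Gu and Wang \cite{GW} and, at sharp regularity, by Ifrim, Pineau, Tataru and Taylor \cite{IPTT}. For non-collinear fields it was proved by Sun, Wang and Zhang \cite{SWZ} and Liu and Xin \cite{LX}. All these results are local in time.

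Without a boundary, small localized perturbations of a uniform field are global, as was shown by Bardos, Sulem and Sulem \cite{BSS}; see also \cite{HXY}. With a free boundary, global solutions of small slope were obtained in two dimensions by Cai and Lei \cite{CL} for current-vortex sheets, and by Cai \cite{Cai} for the plasma-vacuum problem with zero vacuum field. In three dimensions the closest result is that of Wang and Xin \cite{WX}. They proved the global stability of a flat plasma-vacuum interface in a slab with a transversal field, for a plasma with both resistivity and surface tension, and they pointed out that the ideal problem was open. At the linear level, it has long been known that a flat surface crossed by a magnetic field emits Alfv\'en waves \cite{Ch,Hoult,RB}.

We prove global existence in three dimensions with no dissipation and no surface tension, for interfaces of any size and slope. To our knowledge, no global stability theorem for the three-dimensional ideal plasma-vacuum problem has appeared before. Our proof needs both transversality and infinite depth, and it says nothing about the tangential regime.

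We first derive the identity which makes large interfaces accessible. Let $g=0$, $w=\vv-\vH+\e$ and $b=\hH-\e$, and denote normal components by a subscript $n$. Up to a constant, the total pressure on $\Gamma_t$ is $q=\e\cdot b+\frac12|b|^2$. The field $w$ is transported by $\vv+\vH$ under the action of the total pressure. In the vacuum $b$ is a gradient and, by Lemma \ref{lem.nec} below, $b_t=\nb\chi$, where
\begin{equation}\label{chi}
\Delta\chi=0\text{ in }\Omega_t^-,\qquad\D_n\chi=\n\cdot\curl(\vv\times\vH)\text{ on }\Gamma_t,\qquad\nb\chi\in L^2.
\end{equation}
Note that $\n\cdot\curl$ involves only tangential derivatives. Integration by parts gives
\[
\frac d{dt}\int_{\Omega_t^+}\frac{|w|^2}2=-\int_{\Gamma_t}\big(\tfrac12H_n|w|^2+qw_n\big),\qquad
\frac d{dt}\int_{\Omega_t^-}\frac{|b|^2}2=\int_{\Gamma_t}(qv_n-H_n\,\vv\cdot b).
\]
The field $\frac12|b|^2\e-(\e\cdot b)b$ is divergence free, so its flux through $\Gamma_t$ is zero. Adding these three relations, we obtain
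\begin{equation}\label{mono}
\frac d{dt}\Big(\int_{\Omega_t^+}|\vv-\vH+\e|^2dx+\int_{\Omega_t^-}|\hH-\e|^2dx\Big)=-\int_{\Gamma_t}(\vH\cdot\n)|\vv|^2dS.
\end{equation}
Thus the motion of the interface is damped, whatever its shape.

To state the results, fix $\frac12<\alpha<1$ and $\sigma>1$. For a positive function $m$ on $[0,\infty)$, put
\[
\|f\|_{C^{k,\alpha}(m)}=\sup_x m(|x_3|)^{-1}\|f\|_{C^{k,\alpha}(B(x,1))},
\]
where the balls are intersected with the domain of $f$. A solution is called \emph{classical} if:
\begin{itemize}
\item $h,\vv,\vH,\hH$ are $C^1$ in space and time up to the interface, and $p,\nb p$ are continuous up to it;
\item on bounded time intervals, $h$ is bounded in $C^{1,\alpha}$, the fields $\vv,\vH-\e,\hH-\e$ are bounded in $C^{1,\alpha}(m)$, and their time derivatives are bounded in $C^\alpha(m)$, where $m(s)=(1+s)^{-\sigma}$.
\end{itemize}
Initial data $(h_0,\vv_0,\vH_0,\hH_0)$ are called \emph{compatible} if they satisfy the divergence and curl constraints in \eqref{mhd} and
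\begin{equation}\label{comp}
\vH_0=\hH_0,\qquad\vH_0\cdot\nb\vv_0=\nb\chi_0+\vv_0\cdot\nb\hH_0\qquad\text{on }\Gamma_0,
\end{equation}
with $\chi_0$ given by \eqref{chi}. The second condition is the material derivative of the first, and both are necessary for a classical solution. The second one holds, for instance, whenever $\vv_0$ vanishes near $\Gamma_0$.

\begin{theorem}\label{main}
Let $h_*\in C^\infty(\T^2)$ have mean zero. Consider one of the following cases:
\begin{enumerate}
\item[(a)] $g=0$, with $\e$ and $h_*$ arbitrary;
\item[(b)] $h_*=0$, with $\e$ and $g>0$ arbitrary;
\item[(c)] $\e=(0,0,1)$ and $0<g\le\eps$, with $h_*$ arbitrary.
\end{enumerate}
There are $\gamma_0,\eps_0,C>0$, depending only on $\alpha,\sigma,\e,h_*$, and also on $g$ in case {\rm(b)}, with the following property. Let $0\le\gamma\le\gamma_0$, $\rho(s)=(1+|s|)^{-\sigma}e^{-\gamma|s|}$ and $0<\eps\le\eps_0$. If the data are compatible and
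\begin{equation}\label{small}
\|h_0-h_*\|_{C^{1,\alpha}}+\|(\vv_0,\vH_0-\e)\|_{C^{1,\alpha}(\rho)}+\|\hH_0-\e\|_{C^{1,\alpha}(\rho)}\le\eps,
\end{equation}
then \eqref{mhd}--\eqref{bc} has a unique classical solution for all $t\ge0$.

Put $\mu(s)=\eps\rho(s)$ in cases {\rm(a)} and {\rm(b)}, and $\mu(s)=\eps\rho(s)+ge^{-g|s|/2}$ in case {\rm(c)}. Then for all $t\ge0$,
\begin{gather}
\|\vv+\vH-\e\|_{C^{1,\alpha}(\mu(t-\cdot))}+\|\vv-\vH+\e\|_{C^{1,\alpha}(\mu(t+\cdot))}+\mu(t)^{-1}\|\hH-\e\|_{C^{1,\alpha}}\le C,\label{est1}\\
\|h(t)-e^{-gt}h_*\|_{C^{1,\alpha}}\le C\eps,\qquad\|h(t)-h_\infty\|_{L^\infty}\le C\int_t^\infty\mu(s)\,ds,\label{est2}
\end{gather}
for some function $h_\infty$, which is a constant if $g>0$. The plasma scatters to an outgoing Alfv\'en wave: there is a bounded vector field $Z$ on $\T^2\times\R$ such that
\begin{equation}\label{scat}
\sup_{x\in\Omega_t^+}\big(|\vv-Z(x+t\e)|+|\vH-\e-Z(x+t\e)|\big)\to0\quad\text{as }t\to\infty.
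\end{equation}
\end{theorem}

In case (c) the interface undergoes a deformation of order one. By scaling, the theorem gives global solutions for data of any size in a strong field.

\begin{corollary}\label{cor}
Let $g\ge0$, let $h_0\in C^\infty(\T^2)$ have mean $\bar h$, and let $\vv_0,\mathbf b_0$ be smooth divergence free fields with compact support in $\{x_3<h_0\}$. For all sufficiently large $\lambda$, the problem with $\hH_0=(0,0,\lambda)$ and $\vH_0=(0,0,\lambda)+\mathbf b_0$ has a unique global classical solution. Its interface $x_3=h(t,x')$ converges exponentially fast, to a plane if $g>0$, and
\[
\sup_{t\ge0}\big\|h(t)-\bar h-e^{-gt/\lambda}(h_0-\bar h)\big\|_{C^{1,\alpha}}\le C/\lambda .
\]
\end{corollary}

Indeed, $\lambda^{-1}(\vv,\vH,\hH)(t/\lambda,x)$ solves the problem with $\e=(0,0,1)$ and gravity $g/\lambda^2$. After a vertical translation, Theorem \ref{main} applies with $h_*=h_0-\bar h$, $\eps=C/\lambda$ and $\gamma=\gamma_0$.

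The main point of the proof is that the harmonic part of $w$ and the vacuum field satisfy a first order parabolic system on the interface. The linearization of \eqref{mono} shows that this system is exponentially stable on every smooth graph. The pressure gradient has one derivative less than the velocity at the interface, but this derivative is regained by integration along the transversal characteristics. The global solution then comes from a single contraction argument.

Several tools come from earlier work. The separation of the two Alfv\'en waves is the mechanism of \cite{BSS}, Lagrangian coordinates along field lines were used in \cite{LXZ}, and the factor $\Xi$ below is a ghost weight in the sense of Alinhac \cite{Al}. That transversality can replace a sign condition was observed by Wang and Xin \cite{WX2} in the local theory of compressible contact discontinuities.

Section \ref{sec.2} reduces the problem to a wave equation on a fixed domain. The vacuum field and the pressure are estimated in Sections \ref{sec.3} and \ref{sec.4}, and the linearized problem is solved in Section \ref{sec.5}. Section \ref{sec.6} describes the slow fall of a large interface. In Section \ref{sec.7} we solve the reduced problem and justify the reduction. The elliptic estimates are proved in the appendix.

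\section{Reformulation in Lagrangian Coordinates along Field Lines}\label{sec.2}

Put $\nu=g$ in case (c) and $\nu=0$ otherwise, so that $\nu\le\eps$. Let $S^+=\T^2\times(-\infty,0)$, $S^-=\T^2\times(0,\infty)$ and $d=|y_3|$. We write $f|_0$ for the trace on $y_3=0$, and $f^\circ$ for a function on $\T^2$ minus its mean. The extension $E$, the solution operators $\Pi^D_A,\Pi^N_A$, the admissible weights and the spaces $W^{\alpha_1,\alpha_2}(m)$, $\cK(m)$ are defined in the appendix.

Fix a smooth function $\varphi$ with $\varphi(s)=s$ for $s\ge0$ and $\varphi(s)=0$ for $s\le-1$. The reference map
\[
\eta_*(t,y)=(y',0)+\big(y_3+e^{-\nu\varphi(t+y_3)}h_*(y')\big)\e
\]
is a smooth diffeomorphism of the cylinder, with bounds uniform in $t$ and small $\nu$. It sends $y_3=0$ to $\Gamma[e^{-\nu t}h_*]$. Its velocity $v_*=\D_t\eta_*$ is $O(\nu)$ with all derivatives, and $(\D_t+\D_3)\eta_*=\e+2v_*$.

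We label the particles along the initial field lines:
\[
\D_3\eta_0=\vH_0(\eta_0)\text{ in }S^+,\qquad\eta_0|_0=(y',0)+h_0(y')\e.
\]
Since $\vH_0\cdot\n>0$, these lines stay in the plasma. Along them $x_3-y_3$ is bounded, because $\rho$ is integrable. Gr\"onwall's inequality then bounds $\nb\eta_0$ in $C^\alpha(S^+)$, and \eqref{small} gives
\begin{equation}\label{data}
\|\eta_0-\eta_*(0)\|_{C^{1,\alpha}}+\|(\vv_0\circ\eta_0,\ \D_3\eta_0-\e)\|_{C^{1,\alpha}(\rho)}\le C\eps.
\end{equation}

If $\xi$ is small in $C^{1,\alpha}(S^+)$, we extend it to $S^-$ by $E(\xi|_0)$. Then $\eta=\eta_*+\xi$ is a bi-Lipschitz map of the cylinder onto itself. It maps $S^\pm$ by $C^{1,\alpha}$ diffeomorphisms onto the two sides of a surface $\Gamma[h]$, with
\begin{equation}\label{graph}
\|h-e^{-\nu t}h_*\|_{C^{1,\alpha}}\le C\|\xi\|_{C^{1,\alpha}}.
\end{equation}
In particular $\eta_0(S^+)=\Omega_0^+$.

Given a solution, let $\D_t\eta=\vv(t,\eta)$ with $\eta(0)=\eta_0$. Both $\D_3\eta$ and $\vH\circ\eta$ solve the same linear ordinary differential equation in $t$, so they are equal. We associate with $\eta$ the quadruple $\uu=(\xi,z,w,\zeta)$, where
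\begin{equation}\label{u}
\xi=\eta-\eta_*,\quad z=(\D_t+\D_3)\eta-\e,\quad w=(\D_t-\D_3)\eta+\e,\quad\zeta=g(\eta_3|_0)^\circ.
\end{equation}
Thus $z$ and $w$ are the outgoing and the incoming Els\"asser variables.

We now define two operators $P(\uu)$ and $M(\uu)$. They act at each fixed time, and in their definition $\xi,z,w,\zeta$ are regarded as independent, with $\xi$ small. Put $\eta=\eta_*+\xi$ and
\[
V=\tfrac12(z+w)|_0,\quad\beta=\tfrac12(z-w)|_0,\quad Y=(\nb\eta)^{-1},\quad J=\det\nb\eta,\quad A=JYY^T.
\]
Then $D=Y^T\nb$ is the gradient in the variable $x=\eta(y)$. On either side,
\begin{equation}\label{S}
\cS(f,G)=\nb Ef+\Pi_A^D(JYG-A\nb Ef)
\end{equation}
is the $y$-gradient of the finite energy solution of $\Delta_xu=\dv_xG$, $u|_0=f$.

In $S^+$ define
\begin{equation}\label{P}
P=Dq,\qquad\nb q=\cS\big(\e\cdot\beta+\tfrac12|\beta|^2+\zeta,\ w(D\cdot z)-(w\cdot D)z\big).
\end{equation}
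In the sense of distributions in $x$,
\begin{equation}\label{Q}
\Delta_xq=-Q,\qquad Q=D_iw^jD_jz^i-(D\cdot w)(D\cdot z).
\end{equation}

In $S^-$ let $b$ be the harmonic extension of $\beta$, that is $\nb b_i=\cS(\beta_i,0)$ and $b|_0=\beta$. Let $b_\infty$ be its limit at infinity, and define
\begin{equation}\label{M}
\begin{aligned}
\nb\chi&=\Pi_A^N\Big(JY\big(D\times E(V\times(\e+\beta))\big)\Big),\\
M&=\big(D\chi+(V\cdot D)b+(D\times b)\times\e\big)\big|_0-b_\infty.
\end{aligned}
\end{equation}
The first line is the weak form of \eqref{chi}. The last two terms of $M$ vanish for a true vacuum field. They are added to damp any violation of the vacuum constraints. The \emph{reduced problem} is
\begin{equation}\label{red}
(\D_t^2-\D_3^2)\eta+P(\uu)=0\text{ in }S^+,\qquad\D_t\beta=M(\uu),\qquad(\eta,\D_t\eta)|_{t=0}=(\eta_0,\vv_0\circ\eta_0),
\end{equation}
with $\uu$ given by \eqref{u}. The first equation says that $(\D_t-\D_3)z=(\D_t+\D_3)w=-P$.

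\begin{lemma}\label{lem.nec}
A classical solution satisfies $\hH_t=\nb\chi$, with $\chi$ as in \eqref{chi}. It solves \eqref{red} as long as $\xi$ is small in $C^{1,\alpha}$.
\end{lemma}

\begin{proof}
The field $\hH_t$ is divergence and curl free and decays. Hence its circulations vanish, and it is the gradient of a harmonic function. Differentiating $\vH=\hH$ along boundary trajectories gives $\vH\cdot\nb\vv=\hH_t+\vv\cdot\nb\hH$ on $\Gamma_t$. Expanding $\curl(\vv\times\hH)$ and using $\dv\hH=0$, we get
\begin{equation}\label{flux}
\n\cdot\hH_t-\n\cdot\curl(\vv\times\vH)=(\vH\cdot\n)\dv\vv\quad\text{on }\Gamma_t.
\end{equation}
The right side vanishes, which proves $\hH_t=\nb\chi$ and $\D_t\beta=M$. The function $p+\frac12|\vH|^2+gx_3$ has its gradient in $L^2$ and solves \eqref{Q}. Up to a function of $t$, it has the boundary value in \eqref{P}. Its gradient is therefore $P$.
\end{proof}

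Next we introduce the weights. A small $\kappa\in(0,\frac12]$ is fixed by Lemmas \ref{lem.semi}, \ref{lem.bdry} and \ref{lem.ell}, and we take $\gamma_0=\kappa/8$. A large number $L\ge1$ will be fixed in Section \ref{sec.7}, and we assume $L\nu\le\kappa/8$. \emph{Until $L$ is fixed, all constants are independent of $L$, $\nu$ and $\eps$.} Put
\[
\omega(s)=\nu e^{-\nu|s|/2},\quad\varrho=\rho+L\omega,\quad\Xi(t,d)=\exp\Big(L\int_{-\infty}^{t+d}\omega+L\int_{-\infty}^{t-d}\omega\Big)\in[1,e^{8L}],
\]
\[
m_t^\pm(d)=\Xi\,\varrho(t\pm d),\qquad\ell(t)=m_t^\pm(0),\qquad m_t(d)=\Xi\,\big(\varrho(t+d)\varrho(t-d)+\varrho(t)e^{-\kappa d}\big).
\]
In cases (a) and (b) we simply have $\varrho=\rho$ and $\Xi=1$. In all cases $\varrho\le C$, $\varrho(s)\le Ce^{\kappa|s-s'|/4}\varrho(s')$, and both partial derivatives of $\log\Xi$ are bounded by $\kappa/4$. Hence $m_t^\pm$ and $m_t$ are admissible uniformly in $t$, with or without the factor $\Xi$, and $\ell(\tau)\le Ce^{\kappa|t-\tau|}\ell(t)$.

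\begin{lemma}
Let $\Lambda^\pm=\{(\tau,d'):\ \tau\pm d'=t\pm d,\ 0\le\tau\le t,\ d'\ge0\}$. Then
\begin{gather}
\sup_{\Lambda^\pm}m_\tau(d')+\int_{\Lambda^\pm}m_\tau(d')\,d\tau\le Cm_t^\pm(d),\qquad\int_0^t(m_\tau^++m_\tau^-)(d)\,d\tau\le C\,\Xi(t,d),\label{w1}\\
\nu e^{-\nu t}+\nu\int_0^te^{-\nu(t-\tau)}\ell(\tau)\,d\tau\le C\ell(t).\label{w2}
\end{gather}
\end{lemma}

\begin{proof}
On $\Lambda^\pm$ we have
\[
m_\tau(d')\le C\varrho(t\pm d)\,\Xi\,\big(\rho(\tau\mp d')+e^{-\kappa d'/2}+L\omega(\tau\mp d')\big),\qquad\frac{d\Xi}{d\tau}=2L\omega(\tau\mp d')\,\Xi\ge0.
\]
The first two terms in the bracket are integrable, and the third gives an exact derivative. This proves the first bound. The second follows in the same way from $\D_t\Xi=L(\omega(t+d)+\omega(t-d))\Xi$.

In \eqref{w2} we may drop the increasing factor $\Xi$. The contribution of $L\omega$ is at most $2L\omega(t)$. That of $\rho$ is at most $C\omega(t)$ if $\gamma\ge\nu/2$. If $\gamma<\nu/2$, the ranges $\tau\le t/2$ and $\tau\ge t/2$ give $C\omega(t)$ and $C\rho(t)$ respectively.
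\end{proof}

For functions on $[0,\infty)\times\T^2$ we put
\[
[f]_j=\sup_t\frac{\|f(t)\|_{C^{j,\alpha}}}{\ell(t)},\qquad\|f\|_\cB=[f]_1+[\D_tf]_0,\qquad\|f\|_\cG=\sup_t\frac{\|f\|_{C^\alpha([t,t+1]\times\T^2)}}{\ell(t)}.
\]
On $[0,\infty)\times S^+$ we use the norms
\begin{align*}
\|F\|_\cF&=\sup_t\big(\|F\|_{C^\alpha(m_t)}+\|\nb F\|_{\cK(m_t)}\big),\\
\|\uu\|&=\sup_t\Big(\|(\xi,\D_t\xi)\|_{C^{1,\alpha}(\Xi)}+\|(z,\nb z,\D_tz)\|_{C^\alpha(m_t^-)}+\|(w,\nb w,\D_tw)\|_{C^\alpha(m_t^+)}\Big)+[\zeta]_1.
\end{align*}
All functions are continuous in $(t,y)$, and $\xi,z,w$ and the elements of $\cB$ are $C^1$. We write $|\uu|$ for the norm $\|\uu\|$ with $\Xi$ replaced by $1$, so that $\|\uu\|\le|\uu|\le e^{8L}\|\uu\|$. Every estimate below also holds on a finite interval $[0,T]$, with constants independent of $T$.

We call a map $\Phi$ on a ball $\{|\uu|\le c\}$ \emph{regular} if $\Phi=\Phi_1+\Phi_2$, where $\Phi_1$ is linear, $\|\Phi_1(\uu)\|\le C\|\uu\|$, $\Phi_2(0)=0$ and
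\begin{equation}\label{reg}
\|\Phi_2(\uu)-\Phi_2(\uu')\|\le C(|\uu|+|\uu'|)\|\uu-\uu'\|.
\end{equation}
This holds if $\Phi$ is a series of $k$-linear terms, $k\ge1$, bounded by $C^k\|\uu_j\|\prod_{i\ne j}|\uu_i|$ for every $j$. We obtain such series by expanding $Y,J,A$ in powers of $\nb\xi$ and writing
\begin{equation}\label{neu}
\Pi_A=\sum_{k\ge0}\big(-\Pi_{A_*}(A-A_*)\big)^k\Pi_{A_*},
\end{equation}
where $A_*$ is the matrix of $\eta_*$. Each term is built from products and from $E$, $\Pi_{A_*}$ and traces. The weights are admissible with or without $\Xi$, so this factor can be attached to any one argument and carried through these operations. It therefore suffices to check that each operation is bounded.

\section{The Estimates of the Vacuum Field}\label{sec.3}

\begin{proposition}\label{prop.M}
The map $M$ is regular with values in $\cG$. Its linear part is
\[
M_1(V,\beta)=\nb\chi+\curl b\times\e-b_\infty\quad\text{on }\Gamma[e^{-\nu t}h_*].
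\]
Here $b$ and $\chi$ are harmonic above this surface, with $b=\beta$ and $\D_n\chi=\n\cdot\curl(V\times\e)$ on it. Moreover $\|M_1(V,\beta)\|_\cG\le C\|(V,\beta)\|_\cB$.
\end{proposition}

\begin{proof}
The point is the H\"older continuity in time. Let $\cY$ be the space of fields $G$ on $[0,\infty)\times S^-$ with norm
\[
\sup_{t\ge0,\ 0<\tau\le1}\ell(t)^{-1}\Big(\|G(t)\|_{C^\alpha(e^{-\kappa d})}+\tau^{-1}\|G(t+\tau)-G(t)\|_{W^{\alpha,\alpha}(e^{-\kappa d})}\Big).
\]
We have $V,\beta\in\cB$, and $\cB\subset\cG$ are algebras. By \eqref{ext}, $\nb E$ maps $\cB$ into $\cY$. The matrices $\nb\eta_*$ and $\nb\xi$ are bounded and Lipschitz in $t$ with values in $C^\alpha$, so they are multipliers of $\cY$. The operators $\Pi_{A_*}$ are bounded on $\cY$, by Lemma \ref{lem.ell} and the identity
\[
\Pi_{A_*(t)}-\Pi_{A_*(t')}=\Pi_{A_*(t)}\big(A_*(t')-A_*(t)\big)\Pi_{A_*(t')}.
\]
Hence $Db$ and $D\chi$ are regular with values in $\cY$.

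The trace maps $\cY$ into $\cG$. Indeed, passing through the point $(y',\tau)$, we find
\[
|G(t+\tau,y',0)-G(t,y',0)|\le C\ell(t)(\tau^\alpha+\tau\cdot\tau^{\alpha-1})\|G\|_\cY.
\]
Finally, $b_\infty$ is the mean over $\T^2$ of $\beta+\int_0^\infty\D_3b\,dy_3$, so it is Lipschitz in $t$ with weight $\ell$. The assertions now follow from \eqref{M}.
\end{proof}

\section{The Estimates of the Total Pressure}\label{sec.4}

Let $\cH f$ denote the bounded harmonic function below $\Gamma[e^{-\nu t}h_*]$ with boundary value $f$.

\begin{proposition}\label{prop.P}
The map $P$ is regular with values in $\cF$. Its linear part is $P_1=\big(\nb\cH(\e\cdot\beta+\zeta)\big)\circ\eta_*$. Moreover $\|(\nb\cH f)\circ\eta_*\|_\cF\le C[f]_1$.
\end{proposition}

\begin{proof}
Each term of $Q$, and each term of the second argument in \eqref{P}, contains one factor $z$ and one factor $w$, with at most one derivative on each. These terms are therefore bounded in $C^\alpha(m_t)$. The boundary value in \eqref{P} is $O(\ell(t))$ in $C^{1,\alpha}$. Its extension is supported in $d\le1$, where $\ell(t)\le Cm_t$. By Lemma \ref{lem.ell}, $P$ is regular for the norm $\sup_t\|\cdot\|_{C^\alpha(m_t)}$. It is continuous in $t$ with values in $L^2$, and hence continuous in $(t,y)$.

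Let $\mathbf i_j$ be the $j$th coordinate vector and $P^j$ the $j$th component of $P$. Define
\[
K^j=\cS(P^j|_0,-Q\,\mathbf i_j).
\]
By \eqref{ext}, $\nb E(P^j|_0)\in\cK(m_t)$. By Lemmas \ref{lem.mult} and \ref{lem.ell}, $K^j$ is regular for the norm $\sup_t\|\cdot\|_{\cK(m_t)}$.

It remains to see that $K^j=\nb P^j$. We have $K^j=\nb\tilde P^j$, where $\tilde P^j$ is bounded and continuous up to the boundary by \eqref{Kpt}. By \eqref{Q}, both $P^j$ and $\tilde P^j$ solve $\Delta_xu=-\D_{x_j}Q$, and they have the same trace. Their difference is a bounded harmonic function on a half-cylinder which vanishes on the boundary, so it is zero. The same argument with $\xi=z=w=0$ and $\zeta=f$ gives the last assertion.
\end{proof}

\section{The Estimates for the Linearized Problem}\label{sec.5}

For a displacement $X$ with $X,\D_tX,\D_3X\in C^1$, put
\[
\uu[X]=\big(X,\ (\D_t+\D_3)X,\ (\D_t-\D_3)X,\ g(X_3|_0)^\circ\big).
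\]
In this section $z,w,\zeta,V,\beta$ refer to $\uu[X]$. We consider the problem
\begin{equation}\label{lin}
(\D_t^2-\D_3^2)X+P_1=F,\qquad\D_t\beta=M_1(V,\beta)+G,\qquad(X,\D_tX)|_{t=0}=(X^0,X^1).
\end{equation}

\begin{proposition}\label{prop.lin}
Let $\nu$ be small. Suppose that the right side of \eqref{linest} is finite and that
\begin{equation}\label{lincomp}
\D_3X^1|_0=M_1(X^1|_0,\D_3X^0|_0)+G\quad\text{at }t=0.
\end{equation}
Then \eqref{lin} has a unique solution with $\|\uu[X]\|<\infty$, and
\begin{equation}\label{linest}
\|\uu[X]\|\le C\big(\|X^0\|_{C^{1,\alpha}}+\|(\D_3X^0,X^1)\|_{C^{1,\alpha}(\rho)}+\|F\|_\cF+\|G\|_\cG\big).
\end{equation}
\end{proposition}

We first treat the two transport equations, where transversality gains a derivative.

\begin{lemma}\label{lem.tr}
Let $\|F\|_\cF+\|(z_0,w_0)\|_{C^{1,\alpha}(\rho)}\le1$.

{\rm(i)} The solution of $(\D_t+\D_3)w=F$, $w(0)=w_0$, is $C^1$ and satisfies
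\[
\sup_t\|(w,\nb w,\D_tw)\|_{C^\alpha(m_t^+)}+\big\|\nb w|_0\big\|_\cG\le C.
\]

{\rm(ii)} Let also $\|(\beta,\nb'\beta,\D_t\beta)\|_\cG\le1$, with $2\beta(0)=(z_0-w_0)|_0$ and $2\D_t\beta(0)=\D_3(z_0+w_0)|_0$. Then the solution of $(\D_t-\D_3)z=F$, $z(0)=z_0$, $z|_0=w|_0+2\beta$, is $C^1$ and satisfies $\sup_t\|(z,\nb z,\D_tz)\|_{C^\alpha(m_t^-)}\le C$.
\end{lemma}

\begin{proof}
Let $K$ be $F$ or $\nb F$, extended by zero to $S^-$. We claim that
\[
I^\pm(t,y)=\int_0^tK(t-s,y',y_3\mp s)\,ds
\]
is bounded in $C^\alpha(m_t^\pm)$. The pointwise bound follows from \eqref{Kpt} and \eqref{w1}. Now take two points at a distance $\iota\le\frac18$. The values of $s$ for which the first path is within $4\iota$ of the boundary contribute at most $Cm_t^\pm\int_0^{5\iota}s^{\alpha-1}ds$ to the difference. By \eqref{Kpt} and \eqref{w1}, the other values contribute at most
\[
Cm_t^\pm\Big(\iota^\alpha+\int_{4\iota}^1\big(\iota^\theta s^{\alpha-1-\theta}+\iota^\alpha s^{\theta-1-\alpha}\big)ds\Big)\le Cm_t^\pm\iota^\alpha,
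\]
since $\theta>\alpha$. This proves the claim.

As $w=w_0(y',y_3-t)+\int_0^tF(t-s,y',y_3-s)\,ds$, we get the interior bounds in (i). For $0<\tau\le1$, integration along a characteristic gives
\[
|\nb w(t+\tau,y',0)-\nb w(t,y',-\tau)|\le C\ell(t)\tau^\alpha.
\]
Together with the H\"older bound in $y$, this proves the estimate in $\cG$.

For (ii), integrate along the characteristics and differentiate. This gives
\[
\nb z(t,y)=Z_1(t+y_3,y')+\int_0^{\min(t,d)}\nb F(t-s,y',y_3+s)\,ds.
\]
Here $Z_1(\tau,y')=\nb z_0(y',\tau)$ for $\tau<0$. For $\tau>0$, since $\D_tw-F=-\D_3w$,
\[
Z_1=\big(\nb'w|_0+2\nb'\beta,\ 2\D_t\beta-\D_3w|_0\big).
\]
The two conditions at $t=0$ say that $z$ and $Z_1$ are continuous across $t+y_3=0$. The assertion follows from (i) and the claim.
\end{proof}

In applying (ii) we use that $\|\nb'\beta\|_\cG\le C\|\beta\|_\cB$. This follows by interpolating the $C^1$ norm of $\beta(t+\tau)-\beta(t)$ between $C^\alpha$ and $C^{1,\alpha}$.

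We turn to the system on the interface. For $0\le s\le1$, identify $\Gamma[sh_*]$ with $\T^2$. Given $U=(r,\beta):\T^2\to\mathbb C^3\times\mathbb C^3$, let $R$ and $q$ be the bounded harmonic extensions of $r$ and $\e\cdot\beta$ below this surface, and let $R_\infty$ be the limit of $R$. With $M_1$ computed on the same surface, define
\[
\cA_sU=\big(-\e\cdot\nb R-R_\infty-\nb q,\ \ M_1(r+\beta,\beta)\big).
\]
By \eqref{neu}, $\cA_s:C^{1,\alpha}\to C^\alpha$ depends smoothly on $s$.

\begin{lemma}\label{lem.semi}
Let $\kappa$ be small. For $U_0\in C^{1,\alpha}$ and continuous $f$ locally bounded in $C^\alpha$, the problem $\D_tU=\cA_sU+f$, $U(0)=U_0$, has a unique $C^1$ solution locally bounded in $C^{1,\alpha}$. Uniformly in $s$,
\begin{equation}\label{maxreg}
\|U(t)\|_{C^{1,\alpha}}\le Ce^{-2\kappa t}\|U_0\|_{C^{1,\alpha}}+C\sup_{\tau\le t}e^{-2\kappa(t-\tau)}\|f(\tau)\|_{C^\alpha}.
\end{equation}
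The same holds for the operator $r\mapsto-\e\cdot\nb R-R_\infty$.
\end{lemma}

\begin{proof}
\emph{Step 1: the principal symbol.} The Dirichlet-to-Neumann operators of a smooth surface are classical pseudodifferential operators with principal symbol $|k|$ \cite[Chapter 7]{T}. Hence $\cA_s$ is a classical operator of order one. Its principal symbol is found by replacing the surface by its tangent plane, and letting the operator act on $e^{ik\cdot x}$ with $k\ne0$ tangential. Put
\[
a=(\e\cdot\n)|k|+i\,\e\cdot k,\qquad\re a>0.
\]
Let $\lambda\ne-a,-\bar a$ be an eigenvalue of the symbol. Taking the curl of the two equations gives $(\lambda+a)\curl R=0$ and $(\lambda+\bar a)\curl b=0$. Thus $R=\phi\,\nb e^{(ik+|k|\n)\cdot x}$ and $b=\psi\,\nb e^{(ik-|k|\n)\cdot x}$ with numbers $\phi,\psi$. Since $\n\cdot\curl((R+b)\times\e)=|k|(a\phi+\bar a\psi)e^{ik\cdot x}$ on the plane,
\begin{equation}\label{sym}
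(\lambda+a)\phi-\bar a\psi=0,\qquad a\phi+(\lambda+\bar a)\psi=0.
\end{equation}
So $\lambda^2+2(\re a)\lambda+2|a|^2=0$. All eigenvalues of the symbol therefore have real part $-\re a<0$.

\emph{Step 2: $\cA_s$ has no eigenvalue with $\re\lambda\ge0$.} An eigenfunction is smooth, by ellipticity. Since bounded harmonic functions are determined by their traces, we have
\[
(\lambda+\e\cdot\nb)R+R_\infty+\nb q=0,\qquad\lambda b=\nb\chi+\curl b\times\e-b_\infty
\]
below and above the surface respectively. At infinity these give $R_\infty=b_\infty=0$. The fields $\curl R$ and $\dv R$ solve $(\lambda+\e\cdot\nb)f=0$ and decay in the direction $-\e$, so they vanish. Likewise $(\lambda-\e\cdot\nb)\curl b=0$ gives $\curl b=0$. Then $\nb\dv b=\Delta b=0$, so $\dv b=0$, and $b$ is a gradient.

With $V=r+\beta$, integration by parts gives the following relations, where the integrals are taken over the surface:
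\begin{align*}
\re\lambda\,\|R\|_{L^2}^2&=-\re\int\big(\tfrac12e_n|r|^2+(\e\cdot\beta)\bar r_n\big),\\
\re\lambda\,\|b\|_{L^2}^2&=\re\int\big((\e\cdot\beta)\bar V_n-e_n\,\beta\cdot\bar V\big),\\
0&=\re\int\big(\tfrac12e_n|\beta|^2-(\e\cdot\beta)\bar\beta_n\big).
\end{align*}
Their sum is the linear form of \eqref{mono}:
\[
\re\lambda\,\big(\|R\|_{L^2}^2+\|b\|_{L^2}^2\big)=-\frac12\int e_n|V|^2.
\]
As $e_n>0$, we get $V=0$. The field equal to $R$ below the surface and to $-b$ above it is then continuous, divergence free, curl free and decaying. Hence it is zero, and $U=0$.

\emph{Step 3: the estimate.} Regard $\cA=\cA_s$ as an operator on $\mathcal X=C^{\alpha-1/2}$ with domain $C^{1,\alpha-1/2}$. Recall that an operator with symbol in $S^j_{1,0}$ loses $j$ derivatives in the H\"older-Zygmund scale \cite[Chapter 13]{T}. Let $\mathfrak a$ be the principal symbol, cut off near $k=0$. For $\re\lambda\ge0$ and $|\lambda|$ large, Step 1 shows that $(\lambda-\mathfrak a)^{-1}$ is bounded in $S^{-1}_{1,0}$ and is $O(|\lambda|^{-1})$ in $S^0_{1,0}$. Its quantization inverts $\lambda-\cA$ on both sides, up to operators of order zero and size $O(|\lambda|^{-1})$. For the remaining $\lambda$, the operator $\lambda-\cA$ is Fredholm of index zero, and it is injective by Step 2. Therefore
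\[
\|(\lambda-\cA)^{-1}\|_{\mathcal X\to\mathcal X}\le C(1+|\lambda|)^{-1}\quad\text{for }\re\lambda\ge0.
\]
So $\cA$ generates an exponentially decaying analytic semigroup. The space $C^\alpha$ is the real interpolation space with indices $(\frac12,\infty)$ between $\mathcal X$ and the domain. By \cite[Chapter 2]{Lu}, for small $\kappa$,
\[
\|f\|_{C^\alpha}\simeq\sup_{\tau>0}\tau^{1/2}\|\cA e^{\tau\cA}f\|_{\mathcal X},\qquad\|\cA^2e^{\tau\cA}f\|_{\mathcal X}\le C\tau^{-3/2}e^{-2\kappa\tau}\|f\|_{C^\alpha}.
\]
Apply these bounds to $\cA U(t)$ in Duhamel's formula. Since $\tau^{1/2}\int_0^\infty(\tau+t')^{-3/2}dt'=2$ and $\|U\|_{C^{1,\alpha}}\le C\|\cA U\|_{C^\alpha}$, we get \eqref{maxreg}. By interpolation, $U$ is continuous with values in the domain, so it is $C^1$.

The estimate \eqref{maxreg} is stable under perturbations that are small as operators from $C^{1,\alpha}$ to $C^\alpha$. By compactness it is uniform in $s$. For the operator acting on $r$ alone, the symbol is $-a$. Its eigenfunctions with $\re\lambda\ge0$ satisfy $R_\infty=0$ and $(\lambda+\e\cdot\nb)R=0$, so they vanish, and Step 3 applies.
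\end{proof}

We now add gravity and the motion of the reference surface. With $\cA(t)=\cA_{e^{-\nu t}}$ and $R=\cH r$, consider
\begin{equation}\label{bsys}
\left\{\begin{aligned}
\D_tU&=\cA(t)U+(v_*\cdot\nb R-\nb\cH\zeta,\ 0)+f,&U(0)&=U_0,\\
\D_t\zeta&=g(r_3+\beta_3+f_0)^\circ,&\zeta(0)&=g\zeta_0^\circ.
\end{aligned}\right.
\end{equation}

\begin{lemma}\label{lem.bdry}
Let $\kappa$ be small, and then let $\nu$ be small. The system \eqref{bsys} has a unique solution of finite norm, and
\[
\|U\|_\cB+[\zeta]_1\le C\big(\|(U_0,\zeta_0)\|_{C^{1,\alpha}}+[f]_0+[f_0]_1\big).
\]
If $\beta$ and $\zeta$ are given with $[\beta]_1+[\zeta]_1<\infty$, the equation for $r$ alone has a unique solution in $\cB$.
\end{lemma}

\begin{proof}
First omit $\zeta$ and its equation. The full operator at time $\tau\le t$ differs from $\cA(t)$ by $O(\nu(1+t-\tau))$, as a map from $C^{1,\alpha}$ to $C^\alpha$. Lemma \ref{lem.semi} thus gives existence and uniqueness on successive unit intervals. Apply \eqref{maxreg} with the frozen operator $\cA(t)$, and use $(1+t-\tau)e^{-2\kappa(t-\tau)}\ell(\tau)\le C\ell(t)$. On every finite interval we get
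\[
[U]_1\le C\big(\|U_0\|_{C^{1,\alpha}}+[f]_0\big)+C\nu[U]_1,
\]
and the last term is absorbed. The same argument applies to the equation for $r$ alone. This proves the last assertion and settles case (a).

For $g>0$, put $\cT\zeta=\cA(t)^{-1}(\nb\cH\zeta,0)$ and $U=\tilde U+\cT\zeta$. The operator $\cT$ is bounded on $C^{1,\alpha}$, and $\D_t\cT=O(\nu)$. Then $\tilde U$ solves the equation just treated, with source
\begin{equation}\label{src}
f-\cT\D_t\zeta+O(\nu)\zeta,
\end{equation}
where $O(\nu)$ is an operator from $C^{1,\alpha}$ to $C^\alpha$. The equation for $\zeta$ becomes
\begin{equation}\label{zeta}
\D_t\zeta+g\,\mathfrak m\zeta=g(\tilde r_3+\tilde\beta_3+f_0)^\circ,
\end{equation}
where $\mathfrak m\zeta=-(r_3+\beta_3)^\circ$ for $(r,\beta)=\cT\zeta$.

\emph{Case {\rm(c)}.} Here $\mathfrak m$ is the identity, on every graph. Indeed, $(r,\beta)=\cT\zeta$ satisfies $\D_3R+R_\infty+\nb\cH(\beta_3+\zeta)=0$. Hence $R_\infty=0$, and $R_3+\cH(\beta_3+\zeta)$ is independent of $x_3$. It equals its constant limit, so $(r_3+\beta_3)^\circ=-\zeta$. By \eqref{zeta} and \eqref{w2},
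\begin{equation}\label{zest}
[\zeta]_1+g^{-1}[\D_t\zeta]_1\le C\big(\|\zeta_0\|_{C^{1,\alpha}}+[\tilde U]_1+[f_0]_1\big).
\end{equation}
Since $g=\nu$, the coupling in \eqref{src} is $O(\nu)$. The contraction principle gives the result.

\emph{Case {\rm(b)}.} Here $\nu=0$, all operators are Fourier multipliers, and $a=|k|+i\,\e\cdot k$. For $k=0$ we have $\cA=-I$. For $k\ne0$, we add $\zeta$ to the left side of the first equation in \eqref{sym} and adjoin $\lambda\zeta=g|k|(\phi-\psi)$. Every eigenvalue of \eqref{bsys} is therefore $-a$, $-\bar a$ or a root of
\[
\lambda^3+2|k|\lambda^2+(2|a|^2+g|k|)\lambda+2g|k|^2=0.
\]
The roots have negative real parts by the Routh-Hurwitz criterion, because $|a|>0$. As $|k|\to\infty$, two of them have real part $-|k|(1+o(1))$, and the third is $-g|k|^2/|a|^2+o(1)$. Note that $|k|^2/|a|^2\ge|\e|^{-2}$. Thus we may choose $\kappa$ so that all eigenvalues, for all $k$, have real part at most $-3\kappa$, and so that $3\kappa\le g|\e|^{-2}$. The lemma follows for any finite set of modes $|k|\le k_0$.

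For the other modes, solve the stationary equations. We find $\phi=-\zeta/(2a)$ and $\psi=\zeta/(2\bar a)$. So $\cT$ is a multiplier of order zero, and $\mathfrak m=|k|^2/|a|^2$. The seminorms of $e^{-gt\mathfrak m}$ in $S^0_{1,0}$ are $O(e^{-2\kappa t})$, so \eqref{zest} holds again, with $C$ independent of $k_0$. For functions with spectrum in $|k|>k_0$ we have $\|\cdot\|_{C^\alpha}\le Ck_0^{-1}\|\cdot\|_{C^{1,\alpha}}$. The coupling in \eqref{src} is therefore $O(k_0^{-1})$, and we conclude by taking $k_0$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.lin}]
Put $z_0=X^1+\D_3X^0$ and $w_0=X^1-\D_3X^0$. Given $\beta$ and $\zeta$, let $r$ solve its equation in \eqref{bsys} with zero data and zero source. In the reference domain, $R=\cH r$ then satisfies
\[
\D_tR+\e\cdot\nb R+R_\infty+\nb\cH(\e\cdot\beta+\zeta)=0,
\]
because the left side is bounded, harmonic and zero on the boundary. In particular $\D_tR_\infty=-R_\infty$, so $R_\infty=0$. Therefore
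\[
(\D_t+\D_3)(R\circ\eta_*)+P_1=F_r,\qquad F_r=2v_*\cdot(\nb R)\circ\eta_*.
\]
By Proposition \ref{prop.P} and Lemma \ref{lem.mult}, $\|F_r\|_\cF\le C\nu[r]_1$.

Write $w=w'+R\circ\eta_*$, so that $V=w'|_0+r+\beta$. The equations for $(w,\beta,\zeta)$ contained in \eqref{lin} are equivalent to
\[
(\D_t+\D_3)w'=F-F_r,\qquad w'(0)=w_0,
\]
together with \eqref{bsys}, where
\[
f=\big(0,\ M_1(w'|_0,0)+G\big),\quad f_0=w'_3|_0,\quad U_0=(0,\D_3X^0|_0),\quad\zeta_0=X^0_3|_0.
\]
Since $F_r$ is $O(\nu)$, Lemmas \ref{lem.tr}(i) and \ref{lem.bdry} and Proposition \ref{prop.M} show that this system has a unique solution. They also bound $\|(V,\beta)\|_\cB+[\zeta]_1$ by the right side of \eqref{linest}. Propositions \ref{prop.M} and \ref{prop.P} then bound $\D_t\beta$ in $\cG$ and $P_1$ in $\cF$.

Now apply Lemma \ref{lem.tr} with the source $F-P_1$. Its corner conditions hold by the choice of $U_0$ and by \eqref{lincomp}. It gives $z$ and the required bounds on $z$ and $w$. Finally put $X=X^0+\frac12\int_0^t(z+w)\,d\tau$. The transport equations give $\D_t(2\D_3X-z+w)=0$, so $2\D_3X=z-w$. The bound on $X$ follows from \eqref{w1}.
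\end{proof}

\section{The Slow Fall of a Large Interface}\label{sec.6}

\begin{proposition}\label{prop.app}
There is a smooth map $\eta^a=\eta_*+\xi^a$ whose quadruple $\uu^a$, defined by \eqref{u}, satisfies $|\uu^a|\le C/L$. At $t=0$, $\xi^a$ is $O(\nu)$ in $C^{1,\alpha}$, and $z^a,w^a$ are $O(\nu)$ in $C^{1,\alpha}(\rho)$. The errors
\[
F^a=(\D_t^2-\D_3^2)\eta^a+P(\uu^a),\qquad G^a=\D_t\beta^a-M(\uu^a)
\]
satisfy $\|F^a\|_\cF+\|G^a\|_\cG\le C\nu$.
\end{proposition}

\begin{proof}
In cases (a) and (b), take $\xi^a=0$, so that $\uu^a=0$. In case (c), put $h^t=e^{-\nu t}h_*$. We seek bounded harmonic functions, $\phi$ below $\Gamma[h^t]$ and $\psi$ above it, such that
\begin{equation}\label{trans}
\nb\phi+\nb\psi=-h^t\e\quad\text{on }\Gamma[h^t].
\end{equation}
The tangential part holds if $\phi+\psi=-\frac12(h^t)^2$. Let $\mathcal N^\pm$ be the nonnegative Dirichlet-to-Neumann operators of the two sides. The normal part then reads
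\[
(\mathcal N^++\mathcal N^-)\phi=-h^tn_3-\tfrac12\mathcal N^-\big((h^t)^2\big).
\]
The operator on the left is elliptic and self-adjoint, and its kernel consists of the constants. The right side has integral zero over the surface, because $h_*$ has mean zero. So there is a smooth solution. It depends smoothly on the parameter $e^{-\nu t}\in[0,1]$ and vanishes when this parameter is zero. Its gradient decays like $e^{-|x_3|}$.

Put $\Phi(t,y)=(y',y_3+h^t(y'))$ and
\[
\xi^a(t,y)=-\nu\int_{-\infty}^{y_3}(\nb\phi\circ\Phi)(t,y',s)\,ds.
\]
Then $\D_t^j\xi^a=O(\nu^{1+j}e^{-\nu t-d})$, with all derivatives in $y$. Moreover
\[
z^a=2v_*+(\D_t+\D_3)\xi^a,\qquad w^a=(\D_t-\D_3)\xi^a.
\]
Here $v_*=O(\omega(t-d))$ with all derivatives, and $v_*=0$ for $d\ge t+1$. Also $\zeta^a=O(\nu e^{-\nu t})$. Since $\omega\le\varrho/L$ and $\nu\le1/L$, we get $|\uu^a|\le C/L$ and the bounds at $t=0$.

Write $\equiv$ for equality up to $O(\nu^2e^{-\nu t-\kappa d})$ with all derivatives. Such errors are $O(\nu)$ in $\cF$ and in $\cG$. By \eqref{trans},
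\[
\beta^a=\nu\nb\psi,\qquad V^a\equiv-\nu h^t\e,\qquad\zeta^a\equiv\nu h^t,\qquad\beta_3^a+\zeta^a\equiv-\nu\D_3\phi.
\]
Since $\nb\psi$ is curl free and decays, and $V^a\times\e\equiv0$, we have $M_1(\uu^a)\equiv0\equiv\D_t\beta^a$. Since $\eta_*-\Phi=O(\nu(1+d))$ with all derivatives, and $(\D_t^2-\D_3^2)\eta_*=0$, we have
\[
P_1(\uu^a)\equiv-\nu(\nb\D_3\phi)\circ\Phi\equiv-(\D_t^2-\D_3^2)\eta^a.
\]

It remains to bound $P_2(\uu^a)$ and $M_2(\uu^a)$. Every term in their series contains either $w^a=O(\nu e^{-\nu t-d})$, or one of $V^a,\beta^a,\zeta^a=O(\nu e^{-\nu t})$. It has at least one further factor, and all further factors are $O(\nu)$ uniformly. Hence the proofs of Propositions \ref{prop.M} and \ref{prop.P} apply with $\ell$ replaced by $e^{-\nu t}$ and $m_t$ by the admissible weight $e^{-\nu t-\kappa d}$. They give the bound $C\nu^2$ with these weights, and so the bound $C\nu$ in $\cG$ and $\cF$.
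\end{proof}

\section{Global Solutions and Justification of the Reformulation}\label{sec.7}

We seek $\eta=\eta^a+X$, so that $\uu=\uu^a+\uu[X]$. Then \eqref{red} is the problem \eqref{lin} with
\begin{equation}\label{FG}
F=-F^a-P_2(\uu)+P_2(\uu^a),\qquad G=-G^a+M_2(\uu)-M_2(\uu^a).
\end{equation}
By \eqref{data} and Proposition \ref{prop.app}, the norms of $X^0,X^1$ in \eqref{linest} are at most $C\eps$.

\begin{lemma}\label{lem.fix}
There are $L$, $C_1$ and $\eps_0$ such that, for $\eps\le\eps_0$, problem \eqref{red} has exactly one solution with $\|\uu[X]\|\le2C_1\eps$. This solution satisfies $\|\uu[X]\|\le C_1\eps$. The same holds on every interval $[0,T]$.
\end{lemma}

\begin{proof}
Consider the set of all $\tilde X$ with the given Cauchy data and $\|\uu[\tilde X]\|\le2C_1\eps$. It is a complete metric space. For large $C_1$ it is not empty: apply Proposition \ref{prop.lin} with $F=0$ and $G=\rho(t)G_0(y')$, where $G_0$ is determined by \eqref{lincomp}.

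Insert $\uu=\uu^a+\uu[\tilde X]$ in \eqref{FG}. The value $G(0)$ depends only on the Cauchy data, and \eqref{lincomp} becomes
\[
(\vH_0\cdot\nb\vv_0)\circ\eta_0|_0=M(\uu)|_{t=0}.
\]
This is \eqref{comp}. Hence Proposition \ref{prop.lin} defines a map $\tilde X\mapsto X$.

If $2C_1\eps e^{8L}\le1/L$, then $|\uu|\le C/L$. By \eqref{reg} and \eqref{linest}, the map has Lipschitz constant at most $C_0/L$, and
\[
\|\uu[X]\|\le C_0\eps+(C_0/L)\|\uu[\tilde X]\|,
\]
with $C_0$ independent of $L$. Fix a large $L\ge4C_0$, take $C_1\ge2C_0$, and then take $\eps_0$ small. The contraction principle gives the result.
\end{proof}

From now on constants may depend on $L$. The solution satisfies $\|\xi\|_{C^{1,\alpha}}\le C\eps$. The functions $z$ and $w$ are bounded in $C^{1,\alpha}$ with the weights $\mu(t-d)$ and $\mu(t+d)$, and $\mu\le2\eps$. Define
\[
\Omega_t^\pm=\eta(t,S^\pm),\qquad\vv\circ\eta=\D_t\eta,\qquad\vH\circ\eta=\D_3\eta,\qquad\hH\circ\eta=\e+b.
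\]
For small $\eps_0$, both $\vH\cdot\n$ and $(\e+\vv)\cdot\n$ are positive on $\Gamma_t$.

\begin{lemma}\label{lem.suff}
These fields form a classical solution of \eqref{mhd}--\eqref{bc}.
\end{lemma}

\begin{proof}
By construction, $\Gamma_t$ moves with $\vv$ and $\vH=\hH$ on it. The induction equation is the identity $\D_t\D_3\eta=\D_3\D_t\eta$. The momentum equation is the first equation of \eqref{red}, with $p=q-\frac12|\vH|^2-gx_3+c(t)$. By \eqref{P}, we can choose $c(t)$ so that $p=0$ on $\Gamma_t$. It remains to verify the constraints.

\emph{The vacuum.} Since $\nb b\in\cY$, the Lagrangian time derivative of $b$ is bounded in $C^\alpha(S^-)$, and its trace is $\D_t\beta=M$. Now regard $b$ as a function of $(t,x)$. For almost every $t$, the field $b_t$ is bounded and harmonic, with trace $M-V\cdot\nb b$. Hence
\[
b_t=\nb\chi+\curl b\times\e-b_\infty\quad\text{in }\Omega_t^-.
\]
At infinity this gives $\D_tb_\infty=-b_\infty$, so $b_\infty=0$. Taking the curl gives $(\D_t-\e\cdot\nb)\curl b=0$. The backward characteristics $(t-s,x+s\e)$ stay in the vacuum, because $(\e+\vv)\cdot\n>0$. Since $\curl b=0$ initially, it vanishes for all time. Then $\nb\dv b=\Delta b=0$, and decay gives $\dv b=0$. In particular $\hH_t=\nb\chi$.

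\emph{The plasma.} Along the interior characteristics,
\[
(\D_t+\D_3)\nb\eta=\nb z,\qquad(\D_t+\D_3)\nb w=-\nb P.
\]
The same holds for $\D_t-\D_3$, with $z$ and $w$ exchanged. With \eqref{Q}, this gives
\[
(\D_t+\D_3)(D\cdot w)=(\D_t-\D_3)(D\cdot z)=-(D\cdot z)(D\cdot w).
\]
Every backward characteristic of $\D_t+\D_3$ reaches $t=0$, so $D\cdot w=0$. Hence $D\cdot z=2\dv\vv$ is constant along the other family, which starts from $t=0$ or from the boundary. The derivation of \eqref{flux} did not use $\dv\vv=0$, and its left side vanishes because $\hH_t=\nb\chi$. Since $\vH\cdot\n>0$, we get $\dv\vv=0$ on $\Gamma_t$. Thus $D\cdot z=0$ everywhere, and $\dv\vv=\dv\vH=0$.

The regularity required of a classical solution follows from the bound on $\uu$ and from $\nb b,\nb\chi\in\cY$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Existence has just been proved. Since $x_3-y_3$ is bounded, the bounds on $z,w,\beta$ give \eqref{est1}. The first bound in \eqref{est2} is \eqref{graph}. The second follows from $|\D_th|\le C\|V\|_{L^\infty}\le C\mu(t)$. If $g>0$, then $\zeta\to0$ shows that $h_\infty$ is constant.

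In Eulerian variables, $z=\vv+\vH-\e$ satisfies
\[
(\D_t-\e\cdot\nb)z=-w\cdot\nb z-\nb q=O(\varrho(t)),
\]
uniformly in $x$. A line $\tau\mapsto x-\tau\e$ stays in the plasma once it has entered it, and $\varrho$ is integrable. Hence $2Z(x)=\lim_{\tau\to\infty}z(\tau,x-\tau\e)$ exists, and $|z(t,x)-2Z(x+t\e)|\le C\int_t^\infty\varrho$. Since $w\to0$ uniformly, \eqref{scat} follows.

For uniqueness, fix $\frac12<\alpha'<\alpha$ and $1<\sigma'<\sigma$. Decrease $\eps_0$ so that Lemma \ref{lem.fix} also applies with $(\alpha',\sigma',0)$ in place of $(\alpha,\sigma,\gamma)$, and use the norms and constants of these weaker parameters. Take any classical solution with the given data, and let $N(T)$ be the norm of its $\uu[X]$ on $[0,T]$. By interpolation with the stronger bounds of a classical solution, $N$ is continuous.

By Lemma \ref{lem.nec}, the solution satisfies \eqref{red} as long as $N(T)\le2C_1\eps$. The value $N(0)$ is determined by the data through \eqref{red}, so $N(0)\le C_1\eps$. Whenever $N(T)\le2C_1\eps$, Lemma \ref{lem.fix} gives $N(T)\le C_1\eps$. By continuity, this bound holds on the whole interval of existence. Hence every classical solution coincides with the fixed point of Lemma \ref{lem.fix}.
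\end{proof}

\appendix

\section{Weighted Spaces and Some Elliptic Estimates}

Let $S$ be $S^+$ or $S^-$. Put $\delta=\min(d,1)$ and $\theta=(1+\alpha)/2$, so that $\alpha<\theta<1<2\alpha$. A positive integrable function $m$ on $[0,\infty)$ is \emph{admissible} if $m(d)\le C_me^{2\kappa|d-d'|}m(d')$. The estimates below depend on $m$ only through $C_m$.

For $0<\alpha_1<1$ and $\frac12<\alpha_2<1$ we use a boundary layer norm of the type introduced in \cite{GH}:
\[
\|G\|_{W^{\alpha_1,\alpha_2}(m)}=\sup_{y\in S}\frac{\delta^{1-\alpha_2}}{m(d)}\Big(\sup_{B_y}|G|+\delta^{\alpha_1}[G]_{C^{\alpha_1}(B_y)}\Big),\qquad B_y=B(y,\delta/2).
\]
These spaces are contained in $L^2(S)$. Let
\[
\cK(m)=W^{\theta,\alpha}(m)+W^{\alpha,\theta}(m),
\]
with the usual norm of a sum. If $\|K\|_{\cK(m)}\le1$ and $\iota=|y-\tilde y|<\delta/2$, then
\begin{equation}\label{Kpt}
|K(y)|\le Cm\,\delta^{\alpha-1},\qquad|K(y)-K(\tilde y)|\le Cm\big(\iota^\theta\delta^{\alpha-1-\theta}+\iota^\alpha\delta^{\theta-1-\alpha}\big).
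\end{equation}

For $f$ on $\T^2$, let $Ef(\cdot,y_3)$ be the mollification of $f$ at scale $d$, multiplied by a smooth cut-off which equals $1$ near $d=0$ and vanishes for $d\ge1$. The operator $E$ preserves $C^\alpha$ and $C^{1,\alpha}$, and $|\nb^jEf|\le Cd^{\alpha-j}\|f\|_{C^\alpha}$ for $j=1,2$. Hence
\begin{equation}\label{ext}
\|\nb Ef\|_{W^{\theta,\alpha}(m)}\le C\|f\|_{C^\alpha}/m(0),\qquad\|\nb Ef\|_{C^\alpha(m)}\le C\|f\|_{C^{1,\alpha}}/m(0).
\end{equation}

\begin{lemma}\label{lem.mult}
We have $C^\alpha(m)\subset W^{\alpha,\theta}(m)\subset W^{\alpha,\alpha}(m)$. Multiplication by $c\in C^\alpha(S)$ is bounded on these three spaces and on $\cK(m)$. For $c\in C^\alpha(\Xi)$ the same holds, with the weight $\Xi m$ in the target.
\end{lemma}

\begin{proof}
Only the product of $c$ with $G\in W^{\theta,\alpha}$ needs an argument. Write $c=c_1+c_2$ with $c_1=E(c|_0)$. Then $|c_1|+\delta|\nb c_1|\le C\|c\|_{C^\alpha}$, so $c_1G\in W^{\theta,\alpha}$. Since $c_2$ vanishes on the boundary,
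\[
\sup_{B_y}|c_2|+\delta^\alpha[c_2]_{C^\alpha(B_y)}\le C\delta^\alpha\|c\|_{C^\alpha}.
\]
As $2\alpha>\theta$, this gives $c_2G\in W^{\alpha,\theta}$. The estimates are local, so they also apply with the weight $\Xi$.
\end{proof}

Let $A$ be a bounded, symmetric, uniformly positive matrix field on $S$. For $G\in L^2(S)$, let $\Pi^N_AG=\nb u\in L^2$ be determined by
\[
\int_S(A\nb u-G)\cdot\nb\varphi\,dy=0\quad\text{for all }\varphi\text{ with }\nb\varphi\in L^2.
\]
Define $\Pi^D_A$ in the same way, with $u|_0=\varphi|_0=0$. Both operators are bounded and self-adjoint on $L^2$.

\begin{lemma}\label{lem.ell}
Suppose also that $A$ is bounded in $C^1$. There is $\kappa_0>0$ such that, if $3\kappa\le\kappa_0$ and $m$ is admissible, then $\Pi_A^D$ and $\Pi_A^N$ are bounded on $C^\alpha(m)$ and on $W^{\alpha_1,\alpha_2}(m)$. The constants depend on $A$ only through its ellipticity and its $C^1$ norm.
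\end{lemma}

\begin{proof}
Let $\Pi$ be either operator. We use the classical local Schauder estimate \cite{ADN}: on a ball, or on a boundary half-ball with either boundary condition, the H\"older norm of $\nb u$ is bounded by the $L^2$ norm of $\nb u$ and the H\"older norm of $G$ on the doubled ball, with the natural scaling.

\emph{Exponential decay.} Let $G$ be supported in the slab $j\le d\le j+2$. The flux $\int_{\T^2}(A\nb u-G)_3\,dy'$ is independent of $y_3$ and square integrable, so it is zero. For a section $d=s$ outside the slab, let $I(s)$ be the integral of $A\nb u\cdot\nb u$ over the side of the section which does not contain the slab. Let $\bar u$ be the mean of $u$ on the section. Poincar\'e's inequality on $\T^2$ gives
\[
I(s)=\Big|\int_{d=s}(u-\bar u)(A\nb u)_3\,dy'\Big|\le C|I'(s)|.
\]
Hence, for some $\kappa_0>0$,
\begin{equation}\label{sv}
\|\Pi G\|_{L^2(i\le d\le i+2)}\le Ce^{-\kappa_0|i-j|}\|G\|_{L^2}.
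\end{equation}
Summing over slabs and applying the Schauder estimate proves the assertion for $C^\alpha(m)$.

\emph{The kernel.} Let $y\ne\tilde y$ and $\iota=\min(|y-\tilde y|,1)$. If $G$ is supported in $B(\tilde y,\iota/4)$, then \eqref{sv} and the Schauder estimate bound $\Pi G$ on $B(y,\iota/4)$ by $C\iota^{-3/2}e^{-\kappa_0|y_3-\tilde y_3|}\|G\|_{L^2}$. By self-adjointness, the same bound holds from $L^1$ to $L^2$ between these balls, in either direction. One more application of the Schauder estimate shows that, off the diagonal, $\Pi$ has a kernel bounded by $C\iota^{-3}e^{-\kappa_0|y_3-\tilde y_3|}$.

\emph{The boundary layer spaces.} Let $\|G\|_{W^{\alpha_1,\alpha_2}(m)}\le1$ and fix $y$. Write $G=G_1+G_2$, where $G_1$ is the restriction of $G$ to $B_y$. Then $\|\Pi G_1\|_{L^2}\le Cm\,\delta^{\alpha_2+1/2}$. On $B(y,\delta/4)$, the kernel bound and a decomposition into dyadic shells give
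\[
|\Pi G_2|\le Cm\Big(1+\sum_{j\ge0}(2^j\delta)^{\alpha_2-1}\Big)\le Cm\,\delta^{\alpha_2-1}.
\]
Thus the root mean square of $\Pi G$ over $B(y,\delta/4)$ is at most $Cm\,\delta^{\alpha_2-1}$. The interior Schauder estimate gives the required bound on $B(y,\delta/8)$, and a covering argument completes the proof.
\end{proof}

\end{document}
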